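\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
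\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title[Random hypersurfaces over function fields]{On rational points of random hypersurfaces over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be the function field of a curve over $\FF_q$. We prove that if $2d>3n+1$ and $q$ is large in terms of $n$ and $d$, then $100\%$ of the hypersurfaces of degree $d$ in $\PP^n_K$ have no rational point. In this range, and in every characteristic, this is the function field form of the general type half of a conjecture of Poonen and Voloch. The range contains all plane curves of degree at least $4$, as well as hypersurfaces that contain lines.

The main step is a search bound. If the coefficients avoid one fixed differential equation, then a hypersurface that has a rational point has one of height linear in the height of its equation. The proof uses weighted jets, variation of the derivatives of the equation, and descent along a line.
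\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Fix integers $n\geq2$ and $d\geq n+2$. The ground field $\Bbbk$ is finite or algebraically closed, of any characteristic.

Let $B$ be a smooth projective geometrically connected curve of genus $g$ over $\Bbbk$, and put $K=\Bbbk(B)$. For an effective divisor $D$ on $B$ of degree $h$, let $V_D$ be the space of forms
\[
 F=\sum_{|I|=d}f_Ix^I,\qquad f_I\in H^0(B,\cO(D))\subset K,
\]
in $x_0,\ldots,x_n$. Let $X_F\subset\PP^n_K$ be the hypersurface $F=0$. We regard a point $x\in\PP^n(K)$ as a morphism $B\to\PP^n$. Its height is $h(x)=\deg x^*\cO(1)$.

\subsection{Hypersurfaces without rational points}
We prove:

\begin{theorem}\label{thm:main}
Suppose that
\[
 2d>3n+1.
\]
There are constants $q_0$ and $c>0$, depending only on $n$ and $d$, such that if $\Bbbk=\FF_q$ with $q\geq q_0$, then
\[
 \frac{\#\{F\in V_D\ |\ X_F(K)\neq\emptyset\}}{\#V_D}=O\bigl(q^{-ch}\bigr).
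\]
The implied constant depends only on $B$, $n$ and $d$.
\end{theorem}

Here $q$ is fixed and $h\to\infty$. For $K=\FF_q(t)$, one may take $V_D$ to be the forms whose coefficients are polynomials of degree at most $h$.

Poonen and Voloch \cite{PV} conjectured that, over $\mathbb Q$, the hypersurfaces with a rational point have density zero whenever $d>n+1$. They also made a conjecture for $d\leq n$, which Browning--Le Boudec--Sawin \cite{BLS} proved apart from the case of cubic surfaces. Theorem~\ref{thm:main} establishes the function field form of the first conjecture for $2d>3n+1$. For $n=2$ this is the whole conjectured range $d\geq4$.

The theorem falls short of the full conjecture in two ways. It does not treat the degrees $n+2\leq d\leq(3n+1)/2$, and it needs $q\geq q_0$. The proof gives no explicit value for $q_0$.

\subsection{Points of small height}
The difficulty in Theorem~\ref{thm:main} is that a hypersurface might have only points of enormous height. The next theorem excludes this.

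Fix a separating element $t\in K$, and write $f^{[j]}$ for the $j$-th Hasse derivative of $f\in K$ with respect to $t$. For a polynomial $\Theta$ with integer coefficients in variables $f_{I,j}$, $j\geq0$, let $\Theta(F)\in K$ be its value at $f_{I,j}=f_I^{[j]}$. We call $\Theta$ \emph{primitive} if its coefficients have no common divisor. Put
\[
 \Delta=h+g+\deg t.
\]

\begin{theorem}[Search bound]\label{thm:search}
Suppose that $2d>3n+1$. There are a primitive polynomial $\Theta$ and a constant $C$, depending only on $n$ and $d$, such that the following hold for all $\Bbbk,B,t,D$ and every $F\in V_D$ with $\Theta(F)\neq0$.
\begin{enumerate}
\item If $X_F(K)\neq\emptyset$, then there is a point $x\in X_F(K)$ with $h(x)\leq C\Delta$.
\item If $d\geq2n+1$, then every $x\in X_F(K)$ satisfies $h(x)\leq C\Delta$.
\end{enumerate}
\end{theorem}

There is no condition on the size or the characteristic of $\Bbbk$. Over a finite field, (ii) is a height form of the Bombieri--Lang conjecture for these hypersurfaces, with empty exceptional set.

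\begin{remark}[On lines]\label{rem:lines}
For $d\leq2n-3$, every hypersurface of degree $d$ contains a line over $\overline K$. A line defined over $K$ carries points of unbounded height. For $n\geq8$ there are such degrees with $2d>3n+1$, and this is why (i) is a statement about the smallest point.
\end{remark}

Our starting point is the weighted jet method of \cite{GX}, in the relative form used by Chen--Tseng \cite{CT} to prove log bend and break. There the canonical degree is negative, and the divergence of $\sum1/j$ produces a rational curve. Here the canonical degree is positive, and the same sum produces a polynomial on the jet space. The argument has three stages.

\medskip\noindent{\it From weighted jets to an unbalanced bundle}

Let $V$ be the free $\ZZ$-module of forms of degree $d$, of rank $N$, and put
\[
 M=\ker\bigl(V\otimes\cO_{\PP^n}\longrightarrow\cO_{\PP^n}(d)\bigr).
\]
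For a vector bundle $E$ on $B$, let $\nu(E)$ be the largest degree of a line subbundle. Let $x\in X_F(K)$. In Section~\ref{sec:jets} we construct a negatively twisted polynomial on jets, over the Zariski closure of $x$. It may vanish at the jet of $x$. In Section~\ref{sec:leading} we take its leading term there, allowing the higher derivatives of $F$ to vary. These directions are governed by $M$. For every $d\geq n+2$ and $\varepsilon>0$, and for $F$ avoiding a suitable differential equation, Section~\ref{sec:height} then gives
\begin{equation}\label{eq:intro}
 \nu(x^*M^\vee)\geq\Bigl(\frac{d-n-1}{n-1}-\varepsilon\Bigr)h(x)-O(\Delta).
\end{equation}

\medskip\noindent{\it From an unbalanced bundle to a smaller point}

The condition $2d>3n+1$ says that the fraction in \eqref{eq:intro} exceeds $1/2$. A subbundle of degree greater than $h(x)/2$ determines a line through $x$. In Section~\ref{sec:line} we find on this line a point of $X_F$ of less than half the height of $x$.

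\medskip\noindent{\it From a search bound to a count}

The space $V_D$ contains a linear subspace of dimension $h-O(1)$ whose nonzero members have no point, even over $\overline\FF_q(B)$. Hence the forms with a point of height $O(h)$ lie in finitely many cones of codimension $h-O(1)$. Their degrees are at most exponential in $h$, and this suffices when $q$ is large.

\subsection{The Hasse principle}
Local solubility has positive density. Hence we obtain:

\begin{corollary}\label{cor:hasse}
Suppose that $2d>3n+1$ and that $\Bbbk=\FF_q$, with $q$ sufficiently large in terms of $n$ and $d$. As $h\to\infty$, a positive proportion of the forms $F\in V_D$ define a smooth hypersurface that has a point over every completion of $K$ but no point over $K$. Among the everywhere locally soluble $F$, the proportion with this property tends to $1$.
\end{corollary}

\subsection{Earlier work}
Bhargava \cite{Bh} proved that most hyperelliptic curves over $\mathbb Q$ have no rational point as the genus tends to infinity. Over complex function fields, the absence of points on \emph{very general} members of a family is studied in \cite{GHMS}. Such a statement removes countably many subvarieties and gives no count over a finite field. Height bounds for curves, and for varieties with ample cotangent bundle, go back to Grauert \cite{Gr} and Noguchi \cite{No}. A simply connected counterexample to the Hasse principle over a global function field is constructed in \cite{KPS}. In the analytic setting, Guo--Hou--Xie \cite{GHX1} proved that almost every complex hypersurface of degree $d\geq2n-2$ is hyperbolic for $n\geq13$.

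Several ideas below are borrowed. The averaging in Section~\ref{sec:jets} is Demailly's \cite{De}, made algebraic by Cadorel \cite{Ca}. Its formulation by nearly equal row degrees is described in \cite[Section~1.4]{GHX2}, where it is credited to work of OpenAI. Differentiating a jet differential in directions that move the equation is Siu's method \cite{Siu}. The use of a weighted order of vanishing together with slopes follows Faltings--W\"ustholz \cite{FW}. The bundle $M$ is the tool of Clemens, Ein and Voisin \cite{Cl,Ein,Vo}. The appearance of a line near $d=3n/2$ is a feature of Clemens--Ran \cite{CR}. We use no theorem from these papers.

The paper has two Parts. Part~1 (Sections~\ref{sec:jets}--\ref{sec:line}) proves Theorem~\ref{thm:search}. Part~2 (Sections~\ref{sec:count} and \ref{sec:local}) deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:hasse}.

\part{Points of small height}

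\section{Weighted jets of the generic hypersurface}\label{sec:jets}

This section and the next are purely algebraic. Put
\[
 r=n-1,\qquad\gamma=d-n-1.
\]
Fix a real number $\theta$ and an integer $\beta$ with
\begin{equation}\label{eq:theta}
 0<\theta<\gamma/r,\qquad\beta\geq\max\{2,(d+n)/\theta\}.
\end{equation}
Let $\cX$ be the scheme of pairs $(F,x)$, where $F$ is a form of degree $d$ and $x\in\PP^n$ satisfies $F(x)=0$. It is the total space of $M$, so it is smooth over $\ZZ$. For a scheme $Z$, let $J_kZ$ be its jet scheme, with $J_kZ(R)=Z(R[\tau]/(\tau^{k+1}))$.

Let $\KK$ be a field. We call an arc
\[
 (F(\tau),x(\tau))\in\cX(\KK[[\tau]]),\qquad F(\tau)=\sum_{j\geq0}F_j\tau^j,
\]
\emph{generic} if the coefficients of $F_0,F_1,\ldots$ are algebraically independent over the prime field. Nothing is assumed about $x(\tau)$. Fix a generic arc. Let $\kappa_j\subset\KK$ be the field generated by the coefficients of $F_0,\ldots,F_j$, and let $\kappa_\infty$ be the union of these fields.

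The hypersurface $X=\{F_0=0\}$ over $\kappa_0$ is smooth, and $\det\Omega_X\simeq\cO_X(\gamma)$. Put $x=x(0)$. The closure of $x$ in $X_{\kappa_\infty}$ is defined over some $\kappa_{k_0}$. Call the resulting integral $\kappa_{k_0}$-scheme $Y$. For every $k\geq k_0$, the scheme $Y_{\kappa_k}$ is integral and $x$ maps to its generic point.

\subsection{The jet space and its polynomials}

Let $X_k\subset(J_k\PP^n)_{\kappa_k}$ be the closed subscheme of jets satisfying the equation $F(\tau)=0$ modulo $\tau^{k+1}$. This equation defines a smooth hypersurface over $\kappa_k[\tau]/(\tau^{k+1})$. Therefore $X_k\to X_{\kappa_k}$ is a composite of $k$ torsors under the pullback of $T_X$.

Choose local \'etale coordinates $z_1,\ldots,z_r$ on that hypersurface. A jet is determined by its base point and the coefficients in
\[
 z_i(\tau)=z_i(0)+\sum_{j=1}^kz_{ij}\tau^j.
\]
Give $z_{ij}$ weight $j$, and write $z_{\bullet j}=(z_{1j},\ldots,z_{rj})$. A change of coordinates has the form
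\begin{equation}\label{eq:change}
 z'_{\bullet j}=\Gamma z_{\bullet j}+P_j(z_{\bullet1},\ldots,z_{\bullet,j-1}),
\end{equation}
where $\Gamma$ is the Jacobian matrix and $P_j$ has weight at most $j$. Unlike in \cite[Section~2]{CT}, $P_j$ need not be homogeneous, because the equation depends on $\tau$.

By \eqref{eq:change}, the polynomials of weight at most $\ell$ form a vector bundle $\cA_\ell$ on $X_{\kappa_k}$. The \emph{multidegree} of a monomial is $\alpha=(\alpha_1,\ldots,\alpha_k)$, where $\alpha_j$ is its degree in $z_{\bullet j}$. Order multidegrees lexicographically, comparing $\alpha_k$ first. The terms $P_j$ only contribute smaller multidegrees. Hence $\cA_\ell$ has a filtration by subbundles with graded pieces
\begin{equation}\label{eq:graded}
 \bigotimes_{j=1}^k\Sym^{\alpha_j}\Omega_X,\qquad\sum_jj\alpha_j\leq\ell.
\end{equation}
In particular, a nonzero polynomial on a fiber has a well-defined largest multidegree, its \emph{leading multidegree}. Put
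\[
 |\alpha|_\beta=\beta\sum_{j\leq k_0}\alpha_j+\sum_{j>k_0}\alpha_j.
\]

\subsection{Two estimates}

For the rest of this section assume that $y=\dim Y\geq1$. Choose a full flag in $\Omega_X$ at the generic point of $Y$, and take its closure in the flag bundle. This gives a projective birational morphism $\pi:Y'\to Y$, with $Y'$ integral, such that $\pi^*\Omega_X$ is filtered with line bundle quotients $L_1,\ldots,L_r$. Let $H$ be the pullback of $\cO(1)$. In additive notation,
\[
 L_1+\cdots+L_r=\gamma H.
\]

\begin{lemma}[Cohomology]\label{lem:cohomology}
There is a constant $c_0$ with the following property. Let $a\geq0$ and $v_1,\ldots,v_r$ be integers. Put $L=aH+\sum_iv_iL_i$ and $|v|=\sum_i|v_i|$. Then
\[
 \Bigl|h^0(Y',L)-\frac{\deg Y}{y!}a^y\Bigr|+h^1(Y',L)\leq c_0(1+|v|)(1+a+|v|)^{y-1}.
\]
\end{lemma}

\begin{proof}
The sheaves $\pi_*\cO_{Y'}/\cO_Y$ and $R^1\pi_*\cO_{Y'}$ are supported in dimension less than $y$. For $v=0$, the assertion therefore follows from the Leray spectral sequence and Serre vanishing on $Y$.

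In general, write each $L_i$ as a difference of effective Cartier divisors. We pass from $aH$ to $L$ by adding or subtracting one of these divisors $2|v|$ times. Each step changes $h^0$ and $h^1$ by at most the total dimension of the cohomology of a line bundle on that divisor. This is $O((1+a+|v|)^{y-1})$. Indeed, on a projective scheme of dimension $y-1$, the cohomology of a combination of finitely many fixed line bundles is bounded by a polynomial of degree $y-1$ in the coefficients. That standard bound follows from the same restriction argument, by induction on dimension.
\end{proof}

Let $\Lambda_\ell$ be the set of $r\times k$ matrices $(\alpha_{ij})$ of nonnegative integers with $\sum_{i,j}j\alpha_{ij}\leq\ell$. The column sums of such a matrix form a multidegree $\alpha$. Its row sums are $m_i=\sum_j\alpha_{ij}$. Put
\[
 \lambda_k=\sum_{j=1}^k\frac1j,\qquad m=\Bigl\lfloor\frac{\ell\lambda_k}{rk}\Bigr\rfloor,\qquad\rho=\sum_{i=1}^r\Bigl|\frac{m_i}m-1\Bigr|.
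\]

\begin{lemma}[Nearly equal rows]\label{lem:rows}
Given $\varepsilon,\eta>0$, there is $k>k_0$ such that for all large $\ell$:
\begin{enumerate}
\item the average of $\rho(1+\rho)^{y-1}$ over $\Lambda_\ell$ is less than $\eta$;
\item the proportion of matrices in $\Lambda_\ell$ with $|\alpha|_\beta>(r+\varepsilon)m$ is less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$ and let $\ell\to\infty$. The points $(j\alpha_{ij}/\ell)$ equidistribute in the simplex $\{u_{ij}\geq0,\ \sum u_{ij}\leq1\}$. A uniform point of this simplex can be written as $(\xi_{ij}/S)$. Here the $\xi_{ij}$, together with one further variable, are independent exponential random variables of mean one, and $S$ is the sum of all $rk+1$ of them. Thus $m_i/m$ has limiting distribution
\[
 \frac{rk}S\cdot\frac1{\lambda_k}\sum_{j=1}^k\frac{\xi_{ij}}j.
\]

Now let $k\to\infty$. The first factor tends to $1$ in every $L^p$, $p<\infty$. The second has mean $1$ and variance at most $2/\lambda_k^2$. Its $L^p$ norms are bounded, because it is a convex combination of the $\xi_{ij}$. So it also tends to $1$ in every $L^p$. This gives (i). The terms with $j\leq k_0$ contribute $O(1/\lambda_k)$ in mean. Hence the limiting distribution of $|\alpha|_\beta/m$ tends to $r$ in probability, which gives (ii).
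\end{proof}

\subsection{Construction of a negatively twisted polynomial}

\begin{lemma}[The auxiliary polynomial]\label{lem:aux}
There are integers $k>k_0$, $\ell$ and $u$, and a section
\[
 s\in H^0\bigl(Y_{\kappa_k},\cA_\ell(-u)\bigr),
\]
which is nonzero at the generic point and whose leading multidegree $\alpha$ there satisfies
\begin{equation}\label{eq:aux}
 \theta\,|\alpha|_\beta<u.
\end{equation}
\end{lemma}

\begin{proof}
\emph{A section on $Y'$.}
Choose $\varepsilon>0$ with $\theta(r+\varepsilon)<\gamma-\varepsilon$. Let $\eta>0$ be small, take $k$ from Lemma~\ref{lem:rows}, and let $\ell$ be large. Put $a=\lfloor\varepsilon m\rfloor$ and $u'=\gamma m-a$. We extend scalars to $\kappa_k$, which does not change the dimensions in Lemma~\ref{lem:cohomology}.

On $Y'$, the flag refines \eqref{eq:graded}. So $\pi^*\cA_\ell(-u')$ is filtered by line bundles indexed by $\Lambda_\ell$, namely
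\[
 \sum_im_iL_i-u'H=aH+\sum_i(m_i-m)L_i.
\]
Call an index \emph{good} if $|\alpha|_\beta\leq(r+\varepsilon)m$, and \emph{bad} otherwise. Lemmas~\ref{lem:cohomology} and \ref{lem:rows} give
\[
 \frac1{\#\Lambda_\ell}\Bigl(\sum_{\text{good}}h^0-\sum_{\text{all}}h^1\Bigr)
 \geq\Bigl((1-\eta)\frac{\deg Y}{y!}\varepsilon^y-c_1\eta-o(1)\Bigr)m^y
\]
as $\ell\to\infty$, where $c_1$ does not depend on $k$ or $\eta$. We choose $\eta$ so that the right side is positive for large $\ell$. The long exact sequences of the filtration then give
\[
 h^0\bigl(\pi^*\cA_\ell(-u')\bigr)\geq\sum_{\text{all}}h^0-\sum_{\text{all}}h^1>\sum_{\text{bad}}h^0.
\]
If every nonzero section had a bad leading index, the left side would be at most the last sum. Hence some section $s'$ has a good leading index.

\smallskip\noindent\emph{Passage to $Y$.}
The annihilator of $\pi_*\cO_{Y'}/\cO_Y$ is a nonzero ideal sheaf. Choose a nonzero section of its twist by some $\cO(u_0)$, independently of $\ell$. By the projection formula, the product $s$ of this section with $s'$ is a section of $\cA_\ell(u_0-u')$ on $Y_{\kappa_k}$. It has the same leading multidegree as $s'$. Put $u=u'-u_0$. For large $\ell$,
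\[
 u\geq(\gamma-\varepsilon)m-u_0>\theta(r+\varepsilon)m\geq\theta\,|\alpha|_\beta.\qedhere
\]
\end{proof}

\section{The leading term at the given jet}\label{sec:leading}

The polynomial $s$ may vanish at the jet of $x(\tau)$. In this section we replace it by a tensor that does not vanish. The bundles $M$ and $\cO(1)$ are free on each chart $U_i=\{x_i\neq0\}\subset\PP^n_\ZZ$. We fix bases there, and use the induced bases of the bundles constructed from them.

\begin{proposition}[A nonzero tensor]\label{prop:tensor}
For a generic arc, there are a bundle
\[
 \cS=\bigotimes_j\Sym^{c_j}M^\vee,\qquad c=\sum_jc_j\geq0,
\]
an integer $w>\theta c$, and a nonzero vector $\sigma$ in the fiber of $\cS(-w)$ at $x$, with the following property. For each $i$ with $x_i\neq0$, the coordinates of $\sigma$ on $U_i$ are polynomials, with integer coefficients, in finitely many Taylor coefficients of $F(\tau)$ and of the series $x_l(\tau)/x_i(\tau)$.
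\end{proposition}

\begin{proof}
If $\dim Y\geq1$, take $k,u,s,\alpha$ from Lemma~\ref{lem:aux}. If $\dim Y=0$, take $k=k_0$. The $k$-jet of $x(\tau)$ is a $\KK$-point of $X_k$. Let $\cZ\subset X_k$ be its closure, with the reduced structure. It is integral and maps to $Y$.

We construct a nonzero section of $\cS(-w)$ on $\cZ$. If $\dim Y=0$, then $\cO(-1)$ is trivial on $Y$; take $\cS=\cO$ and $w=1$, and go to Step~4. Assume now that $\dim Y\geq1$.

\smallskip\noindent\emph{Step 1: let the higher coefficients of the equation vary.}
Let $\cJ$ be the $\kappa_{k_0}$-scheme of $k$-jets $(\widetilde F(\tau),\widetilde x(\tau))$ of $\cX$ such that
\[
 \widetilde F(\tau)\equiv F(\tau)\pmod{\tau^{k_0+1}},\qquad\widetilde x(0)\in Y.
\]
Put $\cJ_\low=X_{k_0}|_Y$. Truncation gives
\[
 \cJ\longrightarrow\cJ_\low\longrightarrow Y.
\]
The first map is a base change of $J_k\cX\to J_{k_0}\cX$. It is therefore a composite of torsors under the pullback of $T_{\cX/\ZZ}$. The second is a composite of torsors under the pullback of $T_X$.

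The coefficients of $\widetilde F_{k_0+1},\ldots,\widetilde F_k$ define a map from $\cJ$ to an affine space over $\kappa_{k_0}$. Since the arc is generic, this affine space has function field $\kappa_k$, and the generic fiber of the map is $X_k|_{Y_{\kappa_k}}$. The polynomial $s$ is a section of $\cO(-u)$ on this generic fiber. Global sections commute with localization on the base. So, after multiplying by a nonzero element of $\kappa_k$, we may assume that
\[
 s\in H^0(\cJ,\cO(-u)).
\]

Put $\cW=\cJ\times_Y\cZ$ and $\cW_\low=\cJ_\low\times_Y\cZ$. The natural map $\cZ\to\cJ$ gives a section of $\cW\to\cZ$, and hence a section of $\cW_\low\to\cZ$. We pull $s$ back to $\cW$.

\smallskip\noindent\emph{Step 2: bound the order of vanishing.}
Let $\mathfrak m\subset\cO_\cW$ be the ideal of the first section. Let $\mathfrak a\subset\mathfrak m$ be the ideal generated by the ideal of the second. Define
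\[
 \Fil^p=\sum_{\beta b+b'\geq p}\mathfrak a^b\mathfrak m^{b'}.
\]
Locally on $\cZ$, the scheme $\cW_\low$ is an affine space over $\cZ$, and $\cW$ is an affine space over $\cW_\low$. In coordinates centered on the sections, $\Fil$ is the filtration by order of vanishing, where the coordinates of $\cW_\low$ have order $\beta$ and the others have order $1$.

Let $\cN_\low$ and $\cN_\high$ be the restrictions of $\Omega_{\cW_\low/\cZ}$ and $\Omega_{\cW/\cW_\low}$ to the sections. They are $\mathfrak a/\mathfrak a\mathfrak m$ and $\mathfrak m/(\mathfrak a+\mathfrak m^2)$. Since $\beta\geq2$, multiplication gives a well-defined map
\begin{equation}\label{eq:gr}
 \bigoplus_{\beta b+b'=p}\Sym^b\cN_\low\otimes\Sym^{b'}\cN_\high\longrightarrow\Fil^p/\Fil^{p+1}.
\end{equation}
The local coordinates show that it is an isomorphism.

We claim that $s\notin\Fil^{|\alpha|_\beta+1}(-u)$. Restrict to the fiber of $\cW$ over the given $\KK$-point of $\cZ$. Then restrict to the subscheme where $\widetilde F(\tau)\equiv F(\tau)$ modulo $\tau^{k+1}$. This subscheme is the fiber of $X_k$ over $x$, with coordinates $z_{ij}$. The filtration becomes the order of vanishing at the jet of $x(\tau)$, with order $\beta$ for $j\leq k_0$ and order $1$ for $j>k_0$.

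Since $x$ maps to the generic point of $Y_{\kappa_k}$, the restriction of $s$ is a nonzero polynomial with leading multidegree $\alpha$. A translation of the variables does not change the terms of leading multidegree. Hence the expansion of $s$ at the jet of $x(\tau)$ contains a monomial of order $|\alpha|_\beta$. This proves the claim.

Take the largest $p$ with $s\in\Fil^p(-u)$. By \eqref{eq:gr} and \eqref{eq:aux}, we obtain a nonzero section on $\cZ$ of
\begin{equation}\label{eq:leading}
 \Sym^b\cN_\low\otimes\Sym^{b'}\cN_\high\otimes\cO(-u),\qquad\theta(\beta b+b')<u.
\end{equation}

\smallskip\noindent\emph{Step 3: pass to graded pieces.}
By Step~1, $\cN_\low$ is filtered by subbundles with quotients $\Omega_X$, and $\cN_\high$ with quotients $\Omega_{\cX/\ZZ}$. As $\cX$ is the total space of $M$, the last bundle is an extension of $M^\vee$ by $\Omega_{\PP^n}$. These filtrations induce one on the bundle in \eqref{eq:leading}. Since $\cZ$ is integral, some graded piece has a nonzero section. This piece is $\cO(-u)$ tensored with:
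\begin{itemize}
\item symmetric powers of $\Omega_X$, of total degree $b$;
\item symmetric powers of $\Omega_{\PP^n}$;
\item a product $\cS$ of symmetric powers of $M^\vee$, of total degree $c\leq b'$.
\end{itemize}

The bundle $\Omega_{\PP^n}$ is a subbundle of a trivial bundle, because $T_{\PP^n}$ is globally generated. Similarly $T_{\PP^n}$ is a subbundle of a sum of copies of $\cO(2)$, because $\Omega_{\PP^n}(2)$ is globally generated. Since $\gamma+2(r-1)\leq d+n$, it follows that
\[
 \Omega_X\simeq\textstyle\bigwedge^{r-1}T_X\otimes\cO(\gamma)
\]
is a subbundle of a sum of copies of $\cO(d+n)$. Apply these inclusions and project to a suitable summand. We obtain a nonzero section of $\cS(-w)$ on $\cZ$, where $w=u-(d+n)b$. By \eqref{eq:theta} and \eqref{eq:leading},
\[
 w\geq u-\theta\beta b>\theta b'\geq\theta c.
\]

\smallskip\noindent\emph{Step 4: write the section in coordinates.}
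The given $\KK$-point maps to the generic point of $\cZ$, so the value $\sigma$ of the section there is nonzero. The part of $\cZ$ over $U_i$ is closed in the affine space $(J_kU_i)_{\kappa_k}$. Hence the coordinates of $\sigma$ on $U_i$ are polynomials over $\kappa_k$ in the Taylor coefficients of the $x_l(\tau)/x_i(\tau)$. Multiplying $\sigma$ by a common denominator completes the proof.
\end{proof}

\section{From a nonzero tensor to a height inequality}\label{sec:height}

We return to the curve $B$. Since $\Bbbk$ is finite or algebraically closed, it is perfect, and $B$ has line bundles of every degree.

\subsection{Line subbundles and poles}

\begin{lemma}[Line subbundles]\label{lem:bundles}
\leavevmode
\begin{enumerate}
\item A bundle $S$ of rank $2$ on $B$ satisfies $\nu(S)\geq\frac12\deg S-g$.
\item A bundle $E$ on $B$ has a filtration whose quotients are line bundles of degree at most $\nu(E)+2g\operatorname{rk}E$.
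\end{enumerate}
\end{lemma}

\begin{proof}
If $\deg A=\lceil\frac12\deg S\rceil-g$, then $\chi(S\otimes A^{-1})>0$. This proves (i). For (ii), let $L\subset E$ have degree $\nu(E)$. Applying (i) to the inverse image of a line subbundle of $E/L$ gives $\nu(E/L)\leq\nu(E)+2g$. Now use induction on the rank.
\end{proof}

The Hasse derivatives are defined by the unique $\Bbbk$-algebra homomorphism
\[
 T:K\longrightarrow K[[\tau]],\qquad Tf=\sum_{j\geq0}f^{[j]}\tau^j,
\]
with $f^{[0]}=f$ and $Tt=t+\tau$. Let $R$ be the ramification divisor of $t:B\to\PP^1$, defined by the different. Its degree is $2g-2+2\deg t$.

\begin{lemma}[Poles of derivatives]\label{lem:poles}
Let $v$ be a closed point of $B$. If $b\geq0$ and $\ord_vf\geq-b$, then
\[
 \ord_vf^{[j]}\geq-(j+1)b-2j\ord_vR.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer at $v$ and put $a=\ord_vR$. The Hasse derivatives $\partial_i$ with respect to $\pi$ preserve $\cO_v$. With $\varpi=T\pi-\pi$, we have $Tf=\sum_i(\partial_if)\varpi^i$.

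Let $t_v$ be one of $t$, $1/t$ which is regular at $v$. Then $\ord_v\partial_1t_v=a$, and
\[
 \sum_{i\geq1}(\partial_it_v)\varpi^i=Tt_v-t_v\in\tau\cO_v[[\tau]].
\]
Substitute $\varpi=\pi^a\varpi'$ and $\tau=\pi^{2a}\tau'$, and divide by $\pi^{2a}$. The left side becomes a series in $\varpi'$ with coefficients in $\cO_v$, whose linear coefficient is a unit. Hence $\varpi'\in\tau'\cO_v[[\tau']]$, and $T(\cO_v)\subset\cO_v[[\tau']]$. This is the case $b=0$.

Moreover, $T\pi/\pi$ is a unit of $\cO_v[[\tau'/\pi]]$. So for $b\geq1$ we get $\ord_vf^{[j]}\geq-b-j(2a+1)$, which implies the assertion.
\end{proof}

\subsection{The height inequality}

\begin{theorem}\label{thm:height}
Let $d\geq n+2$ and $0<\theta<(d-n-1)/(n-1)$. There are a primitive polynomial $\Theta$ and a constant $C$, depending only on $n,d,\theta$, such that for all $\Bbbk,B,t,D$, every $F\in V_D$ with $\Theta(F)\neq0$, and every $x\in X_F(K)$,
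\[
 \nu(x^*M^\vee)\geq\theta\,h(x)-C\Delta.
\]
\end{theorem}

\begin{proof}
\emph{A generic arc from a sequence of counterexamples.}
Enumerate the primitive polynomials as $\Theta_1,\Theta_2,\ldots$. Their products are primitive by Gauss's lemma. If the theorem is false, then for each $e\geq1$ there is a set of data $(\Bbbk,B,t,D,F,x)$ with
\begin{equation}\label{eq:counter}
 (\Theta_1\cdots\Theta_e)(F)\neq0,\qquad\nu(x^*M^\vee)<\theta\,h(x)-e\Delta.
\end{equation}
Let $\KK$ be the ultraproduct of the fields $K$ for a nonprincipal ultrafilter on the indices $e$. Apply $T$ to the coefficients of $F$ and to homogeneous coordinates of $x$, and take the ultraproduct of each Taylor coefficient. This gives an arc in $\cX(\KK[[\tau]])$.

Every nonzero polynomial over the prime field of $\KK$ is a scalar multiple of the image of some $\Theta_e$. By \eqref{eq:counter}, the arc is therefore generic. Let $\cS,c,w,\sigma$ be given by Proposition~\ref{prop:tensor}.

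That proposition provides finitely many polynomials over $\ZZ$ whose values represent one and the same nonzero vector in all charts containing $x$. This is a finite combination of polynomial equations and inequations. By \L o\'s's theorem, it holds in $K$ for infinitely many $e$. Fix such an index. We obtain a nonzero rational section $\sigma$ of $x^*(\cS(-w))$ on $B$. Its coordinates on $U_i$ are polynomials, independent of $e$, in the $f_I^{[j]}$ and the $(x_l/x_i)^{[j]}$.

\smallskip\noindent\emph{Comparison of degrees.}
At a closed point $v$, choose $i$ such that all $x_l/x_i$ lie in $\cO_v$. The chosen basis on $U_i$ is then a local basis of $x^*(\cS(-w))$ at $v$. By Lemma~\ref{lem:poles}, $\sigma$ is a global section of
\[
 x^*(\cS(-w))\otimes\cO_B\bigl(C_1(D+R)\bigr),
\]
where the integer $C_1$ does not depend on $e$.

Put $\nu=\nu(x^*M^\vee)$. By Lemma~\ref{lem:bundles}(ii), $x^*\cS$ is filtered by line bundles of degree at most $c(\nu+2gN)$. Since $\sigma\neq0$,
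\[
 c(\nu+2gN)-w\,h(x)+C_1(h+\deg R)\geq0.
\]
If $c>0$, divide by $c$ and use $w>\theta c$. If $c=0$, then $h(x)\leq C_1(h+\deg R)$, while $\nu\geq0$ because $M^\vee$ is globally generated. In both cases $\nu\geq\theta\,h(x)-C_2\Delta$, with $C_2$ independent of $e$. This contradicts \eqref{eq:counter} for large $e$.
\end{proof}

\section{The line through a point of large height}\label{sec:line}

\subsection{Descent}

\begin{lemma}[A smaller point]\label{lem:descent}
Let $F\in V_D$ and $x\in X_F(K)$, and put $\nu=\nu(x^*M^\vee)$.
\begin{enumerate}
\item We have $\nu\leq h(x)$.
\item If $\nu>\frac12h(x)$ and $\nu>h+2g(d-1)$, then there is $p\in X_F(K)$ with $h(p)<\frac12h(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cH=x^*\cO(1)$ and $e=h(x)$. Define $E$ by
\[
 0\longrightarrow\cH^{-1}\longrightarrow\cO_B^{\oplus(n+1)}\longrightarrow E\longrightarrow0.
\]
The bundle $E$ is globally generated of degree $e$, so every subsheaf of $E$ has degree at most $e$. Its dual is the bundle of linear forms vanishing at $x$.

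Choose a line subbundle $\cN\subset x^*M^\vee$ of degree $\nu$, and let $\varphi:x^*M\to\cN^{-1}$ be the dual map. Multiplication by a monomial $G$ of degree $d-1$ is a map $E^\vee\to x^*M$, and the images of these maps generate $x^*M$. Composing with $\varphi$ and dualizing, we get maps
\[
 \varphi_G:\cN\longrightarrow E,
\]
not all zero. This proves (i). Assume now the hypotheses of (ii).

\smallskip\noindent\emph{The line.}
Two distinct line subbundles of $E$ of degree greater than $e/2$ would span a subsheaf of degree greater than $e$. So all the $\varphi_G$ factor through a single line subbundle $A\subset E$. Its degree $\delta$ satisfies $\nu\leq\delta\leq e$. Let $S\subset\cO_B^{\oplus(n+1)}$ be the inverse image of $A$. It defines a line in $\PP^n_K$ through $x$, and
\[
 0\longrightarrow A^{-1}\longrightarrow S^\vee\longrightarrow\cH\longrightarrow0.
\]
Restriction of forms to this line gives a surjection
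\begin{equation}\label{eq:restrict}
 x^*M\longrightarrow\ker\bigl(\Sym^dS^\vee\to\cH^d\bigr)\simeq A^{-1}\otimes\Sym^{d-1}S^\vee.
\end{equation}
Its kernel is generated by products of a monomial $G$ and a linear form vanishing on $S$. The map $\varphi$ kills these products, because $\varphi_G$ has image in $A$. Hence $\varphi$ induces a nonzero map
\begin{equation}\label{eq:quotient}
 A^{-1}\otimes\Sym^{d-1}S^\vee\longrightarrow\cN^{-1}.
\end{equation}

\smallskip\noindent\emph{The point.}
Let $P\subset S$ be a line subbundle of largest degree, say $-\mu$. It defines a point $p\in\PP^n(K)$ of height $\mu$. By Lemma~\ref{lem:bundles}(i), $\deg(S/P)^\vee\geq\mu-2g$. So $\Sym^{d-1}S^\vee$ is filtered by line bundles of degree at least $(d-1)(\mu-2g)$. The existence of \eqref{eq:quotient} now gives
\begin{equation}\label{eq:mu}
 (d-1)(\mu-2g)\leq\delta-\nu.
\end{equation}
We have $d\geq4$, $\delta-\nu<e/2$ and $e\geq\nu>6g$. Therefore
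\[
 \mu<\frac e6+\frac e3=\frac e2.
\]

\smallskip\noindent\emph{The point lies on the hypersurface.}
Since $F(x)=0$, the form $F$ is a section of $x^*M\otimes\cO(D)$. Apply \eqref{eq:restrict} and then $S^\vee\to P^{-1}$. We get a section of $A^{-1}\otimes P^{-(d-1)}\otimes\cO(D)$. By \eqref{eq:mu}, this line bundle has degree
\[
 (d-1)\mu-\delta+h\leq2g(d-1)+h-\nu<0.
\]
So the section is zero. In other words, the restriction of $F$ to the line is the product of a linear form vanishing at $x$ and a form vanishing at $p$. Hence $F(p)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:search}}

Since $2d>3n+1$, we can choose $\theta$ with
\[
 \frac12<\theta<\frac{d-n-1}{n-1}.
\]
If $d\geq2n+1$, we choose it with $\theta>1$. Let $\Theta$ and $C_0$ be the polynomial and the constant of Theorem~\ref{thm:height}, and suppose that $\Theta(F)\neq0$. Then
\begin{equation}\label{eq:final}
 \nu(x^*M^\vee)\geq\theta\,h(x)-C_0\Delta\qquad\text{for all }x\in X_F(K).
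\end{equation}
Let $x\in X_F(K)$ have least height. If $h(x)>C\Delta$, with $C$ large in terms of $\theta$, $C_0$ and $d$, then \eqref{eq:final} implies both hypotheses of Lemma~\ref{lem:descent}(ii). This contradicts the choice of $x$, and proves (i).

If $\theta>1$, then \eqref{eq:final} and Lemma~\ref{lem:descent}(i) give $(\theta-1)h(x)\leq C_0\Delta$ for every $x\in X_F(K)$. This proves (ii).\qed

\begin{remark}[On the degree assumption]\label{rem:conics}
The inequality $2d>3n+1$ is used only in this proof. Theorem~\ref{thm:height} and the counting lemmas of Part~2 hold for all $d\geq n+2$. Near $d=3n/2$ conics begin to appear on the generic hypersurface. A point of large height on a conic has $\nu(x^*M^\vee)$ close to $\frac12h(x)$, so a different descent would be needed in lower degrees.
\end{remark}

\part{Counting hypersurfaces}

In this part $\Bbbk=\FF_q$, and $B$ and $t$ are fixed. Implied constants may depend on $B,t,n,d$, but not on $D$. Probabilities refer to the uniform measure on $V_D$.

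\section{Forms with a rational point}\label{sec:count}

\subsection{The differential equation}

\begin{lemma}\label{lem:theta}
Let $\Theta$ be a polynomial in the $f_{I,j}$, $j\leq k$, with nonzero image over $\FF_q$. The probability that $\Theta(F)=0$ is $O_\Theta(q^{-h/(k+1)})$.
\end{lemma}

\begin{proof}
We may assume that $h$ is large. Put $m=\lfloor(h-2g+1)/(k+1)\rfloor$. The number of closed points of degree $m$ is asymptotic to $q^m/m$. So there is such a point $v$ outside $D$, $R$ and the poles of $t$.

By Riemann--Roch, $H^0(B,\cO(D))$ surjects onto $\cO_v/\mathfrak m_v^{k+1}$. Since $t$ is \'etale at $v$, the map $T$ induces an isomorphism of this ring with $\Bbbk(v)[\tau]/(\tau^{k+1})$. Thus the values at $v$ of the $f_I^{[j]}$, $j\leq k$, are independent and uniform in $\Bbbk(v)$. By the Schwartz--Zippel lemma, $\Theta(F)$ vanishes at $v$ with probability at most $q^{-m}\deg\Theta$.
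\end{proof}

\subsection{Points of given height}

For a closed subset $Z$ of an affine space over $\overline\FF_q$, let $\deg Z$ be the sum of the degrees of its irreducible components. We use three standard facts; see \cite{He} and \cite[Section~2]{CM}.
\begin{itemize}
\item If $Z$ is defined by $m$ equations of degree at most $b$, then $\deg Z\leq b^m$.
\item The closure of the image of $Z$ under a linear map has degree at most $\deg Z$.
\item The number of $\FF_q$-points of $Z$ is at most $q^{\dim Z}\deg Z$.
\end{itemize}

\begin{lemma}[Points of height $e$]\label{lem:count}
Uniformly in $e\geq0$, the probability that $X_F$ has a $K$-point of height $e$ is
\[
 O\bigl((d+1)^{de+h}q^{-h}\bigr).
\]
\end{lemma}

\begin{proof}
There are $O(1)$ isomorphism classes of line bundles $\cH$ of degree $e$ on $B$. Fix one, and extend scalars to $\overline\FF_q$. Let $\Sigma$ be the set of $F\in V_D\otimes\overline\FF_q$ such that $F(x)=0$ for some nonzero $x\in H^0(\cH)^{\oplus(n+1)}$. It is a closed cone, because these vectors $x$ form a projective space up to scaling. It contains every $F$ which has a $K$-point $x$ with $x^*\cO(1)\simeq\cH$.

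\smallskip\noindent\emph{The degree.}
The element $F(x)$ lies in $H^0(\cH^d(D))$, which has dimension at most $de+h+1$. So the set of pairs $(F,x)$ with $F(x)=0$ is defined by that many equations of degree $d+1$. The set $\Sigma$ is the union of the closures of the projections of those components that are not contained in $\{x=0\}$. Hence
\[
 \deg\Sigma\leq(d+1)^{de+h+1}.
\]

\smallskip\noindent\emph{The dimension.}
Fix a function $\pi\in K$ with a simple zero at some closed point, and put
\[
 F^\circ=\sum_{i=0}^n\pi^ix_i^d.
\]
This form has no nontrivial zero over $\overline\FF_q(B)$. Indeed, since $d>n$, the orders of its nonzero terms at a simple zero of $\pi$ are distinct modulo $d$.

Let $D_0$ be the polar divisor of $\pi^n$. The linear subspace
\[
 H^0\bigl(\cO(D-D_0)\bigr)\cdot F^\circ\subset V_D\otimes\overline\FF_q
\]
has dimension at least $h-O(1)$ and contains no nonzero element of $\Sigma$. Every component of $\Sigma$ is a cone, so it has codimension at least $h-O(1)$. The bound on the number of $\FF_q$-points now proves the lemma.
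\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\Theta$ and $C$ from Theorem~\ref{thm:search}, and let $k$ be the highest order of a derivative in $\Theta$. If $X_F(K)\neq\emptyset$, then either $\Theta(F)=0$, or $X_F$ has a point of height at most $Ch+O(1)$. Since $\Theta$ is primitive, Lemma~\ref{lem:theta} applies in every characteristic. Together with Lemma~\ref{lem:count}, it bounds the probability that $X_F(K)\neq\emptyset$ by
\[
 O\bigl(q^{-h/(k+1)}\bigr)+O\bigl((d+1)^{(dC+1)h}q^{-h}\bigr).
\]
The theorem follows with $q_0=(d+1)^{2(dC+1)}$ and $c=\min\{1/2,1/(k+1)\}$.\qed

\section{Local solubility}\label{sec:local}

The following is the usual sieve of Ekedahl and Poonen; compare \cite{Po,PV}. We give the short proof in the form needed here.

\begin{lemma}\label{lem:local}
If $q$ is sufficiently large in terms of $n$ and $d$, then the probability that $X_F$ has a point over every completion of $K$ has positive lower limit as $h\to\infty$.
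\end{lemma}

\begin{proof}
Let $\mathcal B$ be the closed cone in the affine space $V\otimes\FF_q$ consisting of the forms that are zero or geometrically reducible. It has codimension at least $2$, and it does not contain $G=x_0^{d-1}x_1+x_2^d$.

View $F$ as a section of $V\otimes\cO(D)$. Call a closed point $v$ \emph{bad} if the value of $F$ at $v$ lies in $\mathcal B$. If $v$ is not bad, then the reduction of $X_F$ at $v$ is geometrically integral. For $q$ large in terms of $n$ and $d$, it has a smooth rational point by Lang--Weil \cite{LW}. This point lifts to $K_v$ by Hensel's lemma. So it suffices to bound from below the probability that there is no bad point.

\smallskip\noindent\emph{Points of degree at most $h/2$.}
Put $q_v=\#\Bbbk(v)$ and $b_v=q_v^{-N}\#\mathcal B(\Bbbk(v))$. Then $b_v<1$ and $b_v=O(q_v^{-2})$, so $\sum_vb_v$ converges. For large $h$, Riemann--Roch shows that a point of degree at most $h/2$ is bad with probability $b_v$. It also shows that these events are independent for any fixed finite set of points.

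\smallskip\noindent\emph{Points of degree greater than $h/2$.}
Choose linear coordinates on $V\otimes\FF_q$ with $G$ as the last basis vector. Since $G\notin\mathcal B$, some homogeneous polynomial $P_1$ vanishes on $\mathcal B$ and is monic in the last coordinate. Since $\dim\mathcal B\leq N-2$, some nonzero homogeneous polynomial $P_2$ in the first $N-1$ coordinates vanishes on $\mathcal B$.

The probability that $P_2(F)=0$ tends to zero, by the Schwartz--Zippel lemma. Fix the first $N-1$ coordinates of $F$ so that $P_2(F)\neq0$. Then $P_2(F)$ vanishes at no more than $2\deg P_2$ points $v$ of degree greater than $h/2$. Such a point can be bad only if the last coordinate takes one of at most $\deg P_1$ values there. Each value has probability at most
\[
 q^{h^0(D-v)-h^0(D)}\leq q^{g-h/2}.
\]
So the probability of a bad point of degree greater than $h/2$ tends to zero.

It follows that the probability that there is no bad point tends to $\prod_v(1-b_v)>0$.
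\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hasse}]
The singular forms lie in a proper closed subset of $V\otimes\FF_q$. By Lemma~\ref{lem:theta} with $k=0$, the hypersurface $X_F$ is smooth with probability tending to $1$. By Theorem~\ref{thm:main}, it has no $K$-point with probability tending to $1$. Both assertions now follow from Lemma~\ref{lem:local}.
\end{proof}

\end{document}
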